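# Exponential mixing for singular-hyperbolic attractors in dimension three

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider a singular-hyperbolic attractor with a singularity, for a $C^2$ flow in dimension three. We prove that its physical measure mixes exponentially, unless every unstable separatrix converges to a singularity or a periodic orbit and the periodic orbits are not all homoclinically related. We assume no smoothness of the stable foliation, no dissipativity and no non-integrability. The exception is necessary: we construct such an attractor that is not even topologically mixing. The key observation is that the bunching condition, which may fail pointwise, always holds on average.

## 1. Introduction

Let $X$ be a $C^2$ vector field with flow $\varphi_t$ on a closed connected Riemannian 3-manifold $M$. An *attractor* is a compact transitive set $\Lambda=\bigcap_{t\ge0}\varphi_t(U)$, not a single orbit, where $U$ is open and $\varphi_t(\overline U)\subset U$ for $t>0$. Only a neighbourhood of $\Lambda$ matters, so attractors in $\mathbb R^3$ are included.

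The attractor is *singular-hyperbolic* if its singularities are hyperbolic and there is a dominated splitting $T_\Lambda M=E^s\oplus E^{cu}$, where the line $E^s$ is uniformly contracted and area in $E^{cu}$ is uniformly expanded. Lorenz attractors are the basic examples. Such an attractor has a unique physical measure $\mu$ [APPV, AM3]. We say that $\mu$ *mixes exponentially* if for each $\eta\in(0,1]$ there are $C,c>0$ with

$$\Big|\int \Phi\,(\Psi\circ\varphi_t)\,d\mu-\int\Phi\,d\mu\int\Psi\,d\mu\Big|\le Ce^{-ct}\|\Phi\|_{C^\eta}\|\Psi\|_{C^\eta}\qquad(t\ge0).$$

Sumi, Varandas and Yamamoto [SVY] showed that a singularity rules out the specification property, the classical route to mixing and to statistical properties. Araújo and Varandas [AV] conjectured that singularities nevertheless produce robust exponential mixing. They also noted that it was unknown whether all these attractors are topologically mixing.

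### Previous results

* Luzzatto, Melbourne and Paccaut [LMP] proved mixing for geometric Lorenz attractors whose quotient map is locally eventually onto.
* Exponential mixing is known when the strong stable foliation is at least $C^{1+\alpha}$ and a non-integrability condition holds [AV, AM1, AT, ABV]. This covers the classical Lorenz equations. Smoothness of the foliation is obtained from a strong dissipativity assumption. In general the foliation is only Hölder.
* Without smoothness, Araújo and Melbourne [AM3] proved superpolynomial mixing for an open and dense set of singular-hyperbolic attractors. They wrote that "automatic rates of mixing, or any results on exponential decay of correlations, seems beyond current techniques when the stable foliation is not smooth".
* Tsujii and Zhang [TZ] proved exponential mixing for topologically mixing $C^\infty$ Anosov flows in dimension three.

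Two preprints announce results without smoothness: [P1] for a $C^2$-open, $C^1$-dense set of singular-hyperbolic attracting sets, and [P2] for mixing codimension-one hyperbolic attractors. The reduction in [P1, (2.3)] uses the identity $\chi\circ\widehat F-\chi=r-r\circ\pi$ for Sinai's transfer function $\chi$. Telescoping gives an additional term $\chi\circ\widehat F\circ\pi$, which is a priori only Hölder. Controlling such a term is the difficulty addressed here. We use neither preprint.

### New results

A *separatrix* is a component of $W^u(\sigma)\setminus\{\sigma\}$, where $\sigma\in\Lambda$ is a singularity.

**Theorem A.** *Let $\Lambda$ be a singular-hyperbolic attractor of a $C^2$ vector field in dimension three, containing a singularity. Then $\mu$ mixes exponentially, unless both of the following hold.*

1. *Every separatrix converges to a singularity or to a periodic orbit.*
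2. *There are periodic orbits $p,q\subset\Lambda$ with $W^u(p)\cap W^s(q)=\emptyset$, and some separatrix converges to $q$.*

**Corollary.** *In this setting $\mu$ mixes exponentially in each of the following cases.*

* *All periodic orbits in $\Lambda$ are homoclinically related.*
* *$X$ belongs to a certain $C^1$-open and dense set of vector fields.*
* *$X$ is Kupka–Smale.*
* *$\Lambda$ is a geometric Lorenz attractor with quotient slope greater than $\sqrt2$, as in [SVY], whatever its dissipation.*

Indeed, (2) fails in each case. The second case reduces to the first by Crovisier and Yang [CY, Theorem B]. In the third, a separatrix inside $W^s(q)$ would be a non-transverse intersection. In the fourth, the quotient map is locally eventually onto.

**Theorem B.** *There is a $C^\infty$ singular-hyperbolic attractor in $\mathbb R^3$, containing a singularity, which is not topologically mixing and whose physical measure is not weakly mixing.*

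The method also applies without singularities. Call a hyperbolic attractor *jointly integrable* if, for all sufficiently close $a,b\in\Lambda$ on one local strong stable leaf, the local strong stable leaves through points of $W^{uu}_{loc}(a)$ near $a$ meet $W^{uu}_{loc}(b)$.

**Theorem C.** *Let $\Lambda\ne M$ be a hyperbolic attractor of a $C^2$ vector field in dimension three. If it is not jointly integrable, then $\mu$ mixes exponentially.*

### Method

The derivative of the stable holonomy is formally a series, which converges uniformly under bunching [PSW]. In dimension three its terms are controlled by the volume Jacobian of the flow. Integrating that Jacobian gives $\operatorname{vol}\varphi_t(U)$, which decays exponentially. So the series converges in $L^1$, and roof functions have slightly more than one derivative in $L^1$ (§3).

We build an induced Markov map in §4, in the manner of Young [Y]. In §5 we show that this weak regularity suffices for an estimate of Dolgopyat's type [D]. There we pair inverse branches, as in [BW], and use a non-concentration estimate in the spirit of [BD]. In §6 we analyse the integrable case. As in [LMP], the obstruction comes from the unbounded passage time near a singularity.

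## 2. Preliminaries

Throughout, $\Lambda\neq M$ is a singular-hyperbolic attractor. The letters $C,c$ denote positive constants that may change from line to line. We use the following known facts, with $U$ small.

**(F1)** [MPP] On $\Lambda$ we have $X\in E^{cu}$. Compact invariant subsets of $\Lambda$ without singularities are hyperbolic of saddle type. Each singularity $\sigma$ has real eigenvalues $\lambda_{ss}<\lambda_s<0<-\lambda_s<\lambda_u$, and $W^{ss}(\sigma)\cap\Lambda=\{\sigma\}$. In particular, $\Lambda\ne M$ is automatic if there is a singularity.

**(F2)** [AM2, AM3] The bundle $E^s$ extends to an invariant Hölder line field near $\overline U$. It is tangent to an invariant foliation $W^{ss}$ with uniformly $C^2$ leaves and Hölder holonomies.

**(F3)** [APPV, AM3] The support of $\mu$ is $\Lambda$, and Lebesgue almost every point of $U$ is generic for $\mu$.

Let $A_t(z)$ be the map induced by $D\varphi_t(z)$ on the plane bundle $TM/E^s$. Put $J_t=|\det A_t|$ and $s_t=\|D\varphi_t|E^s\|$, so that $|\det D\varphi_t|=s_tJ_t$. There are $0<\lambda\le L$ such that, on $U$ and for $t\ge0$,

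$$s_t\le Ce^{-\lambda t},\quad s_t\|A_t^{-1}\|\le Ce^{-\lambda t},\quad J_t\ge ce^{\lambda t},\quad \|D\varphi_{\pm t}\|\le e^{Lt}.\tag{1}$$

We also use the usual consequences of domination. Narrow centre-unstable cones are forward invariant, and narrow stable cones are backward invariant, after a fixed time. Curves of bounded curvature tangent to the stable cone expand under backward iteration, with bounded curvature and distortion, while they stay near $\Lambda$.

### A norm

Let $0<\kappa\le\alpha/2$, with $\alpha\le1$. For a function $u$ on an interval of bounded length, put

$$\|u\|_*=\sup_{0<\delta\le1}\ \inf_{u=u_1+u_2}\big(\delta^{\alpha/2}\|u_1\|_{C^\alpha}+\delta^{-\kappa}\|u_2\|_{L^1}\big).$$

**Lemma 1.** *(i) We have $\|u\|_{L^1}\le C\|u\|_*$. If $E_{\mathcal P}$ denotes averaging over a partition into intervals of length at most $\delta\le1$, then $\|u-E_{\mathcal P}u\|_{L^1}\le C\delta^\kappa\|u\|_*$.*

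*(ii) If $H$ is a $C^{1+\alpha}$ embedding into the domain of $u$, then $\|(u\circ H)H'\|_*\le C_H\|u\|_*$. If $|H'|\le\ell\le1$ and $\log|H'|$ has $\alpha$-Hölder seminorm at most $D$, one can take $C_H=C(D)\ell^\kappa$.*

*Proof.* For (i), decompose $u$ at scales $1$ and $\delta$ respectively. For (ii), the operation does not increase $L^1$ norms and is bounded on $C^\alpha$. In the second case its $C^\alpha$ norm is at most $C(D)\ell$. Decomposing $u$ at scale $\delta\ell$ then gives the factors $C(D)\ell^{1-\alpha/2}$ and $\ell^\kappa$. ∎

## 3. Regularity of the stable holonomy

### 3.1 Decay of volume

The next lemma is a quantitative form of the zero volume theorem of [AAPP].

**Lemma 2.** $\operatorname{vol}\varphi_t(U)\le Ce^{-ct}$.

*Proof.* We first show that $\Lambda$ contains no $C^1$ arc tangent to the stable cone. Otherwise the backward iterates of such an arc accumulate on a complete strong stable leaf. Then $Z=\{z:W^{ss}(z)\subset\Lambda\}$ is nonempty, compact and invariant. By (F1) it contains no singularity and is hyperbolic. Since $Z$ contains its stable manifolds, its unstable set is a neighbourhood of $Z$. A dense backward orbit of $\Lambda$ enters this neighbourhood, so $Z=\Lambda$. An attractor contains its unstable set. Hence $\Lambda$ is open and $\Lambda=M$, a contradiction.

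Take a slightly larger trapping region $U_1\supset\overline U$, a large time $T$ and a small length $\ell$. Consider arcs in $U_1$ tangent to the stable cone, with bounded curvature and length in $[\ell,2\ell]$. Apply $\varphi_{-T}$, cut the image into pieces of such lengths, discard those disjoint from $\overline U$, and repeat. The retained pieces are arcs of the same kind.

There is $N$ such that every such arc has a discarded descendant within $N$ steps. Otherwise compactness gives an arc tangent to the stable cone whose backward orbit stays in $\overline U_1$, and this arc lies in $\Lambda$.

By bounded distortion, a definite proportion of the surviving part of the initial arc is therefore discarded every $N$ steps. Points of $\varphi_t(U)$ survive until time $t$, so they occupy length at most $Ce^{-ct}$. Integrate over a smooth foliation tangent to the stable cone. ∎

### 3.2 Boxes

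Let $\gamma:I\to U$ be a short smooth curve through a regular point of $\Lambda$, transverse to $E^s\oplus\mathbb RX$. For small $\eta>0$ define the *plaques* $P(y)=W^{ss}_\eta(\gamma(y))$ and the *box*

$$B=\{\varphi_s(z):z\in P(y),\ y\in I,\ |s|<\eta\}.$$

Define $\pi=(\xi,\theta):B\to\mathbb R^2$ by $\pi(\varphi_sz)=(y,s)$ for $z\in P(y)$. This map is Hölder. We always take boxes small, and compactly contained in slightly larger boxes.

For $z\in B$ write $z_k=\varphi_k(z)$, and let $x_k$ be the norm of $X(z_k)$ in $TM/E^s$. The vector $X(z_k)$ stays in the centre-unstable cone. Hence $x_k\asymp|X(z_k)|$ and $x_0\asymp1$. Put $\beta=\lambda/(2L)$ and

$$b_n=x_n\sum_{k=0}^n\frac{J_k}{x_k^2},\qquad G_n=(n+1)\sum_{k=0}^ne^{-\lambda(n-k)/2}\,\frac{s_kJ_k}{x_k^{3-\beta}}.$$

**Lemma 3 (bunching on average).** *On $B$ we have $\|A_n\|\le Cb_n$ and $s_nb_n^2/J_n\le CG_n$. Moreover $\int_BG_n\,d\mathrm{vol}\le Ce^{-cn}$.*

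*Proof.* Use orthonormal frames of $TM/E^s$ whose first vector is parallel to $X$. Then $A_1(z_k)$ is upper triangular with bounded entries. Up to sign, its diagonal entries are $x_{k+1}/x_k$ and $J_1(z_k)x_k/x_{k+1}$. Multiplying these matrices, and using $x_{k+1}\asymp x_k$, gives $\|A_n\|\le Cb_n$.

By Cauchy–Schwarz,

$$\frac{s_nb_n^2}{J_n}\le(n+1)\sum_{k=0}^n\frac{s_kJ_k}{x_k^3}\;x_n\;\Big[\frac{s_n}{s_k}\cdot\frac{J_kx_n}{J_nx_k}\Big].$$

The last fraction is the modulus of a diagonal entry of $A_{n-k}(z_k)^{-1}$. By (1), the bracket is at most $Ce^{-\lambda(n-k)}$. Also

$$x_n\le C\min(1,e^{L(n-k)}x_k)\le Ce^{\lambda(n-k)/2}x_k^\beta .$$

This proves the second inequality.

The singularities are hyperbolic, so $|X|^{\beta-3}\in L^q(U)$ for some $q>1$. Changing variables, and then using Hölder's inequality and Lemma 2, gives

$$\int_B\frac{s_kJ_k}{x_k^{3-\beta}}\,d\mathrm{vol}\le C\int_{\varphi_k(U)}|X|^{\beta-3}\,d\mathrm{vol}\le Ce^{-ck}.$$

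Sum over $k$. ∎

**Proposition 4.** *For every sufficiently small $\alpha>0$ there is $\kappa>0$ with the following properties. The map $\xi$ is a $C^{1+\alpha}$ submersion. If $\zeta$ is a $C^{1+\alpha}$ curve in $B$ with $\xi\circ\zeta=\mathrm{id}$, then $\theta\circ\zeta$ is absolutely continuous and*

$$\|(\theta\circ\zeta)'\|_*\le C(1+\|\zeta\|_{C^{1+\alpha}})^2 .$$

*Proof.* **Approximation.** Let $e_0$ be a smooth line field close to $E^s$. Put $e_n=\varphi_n^*e_0$ and $e_\infty=E^s$. The integral curves of the $e_n$ have uniformly bounded curvature and converge locally to strong stable leaves. Let $\pi^n=(\xi^n,\theta^n)$ be the projection along $e_n$ to the surface $\Sigma=\{\varphi_s\gamma(y)\}$, in coordinates $(y,s)$. For finite $n$ it is $C^1$, and $\pi^n\to\pi$ uniformly.

Fix $n\le\infty$ and $z\in B$, and let $z'\in\Sigma$ be the projection of $z$. For $k\le n$, the points $z_k$ and $z'_k$ are joined by an integral curve of $e_{n-k}$ of length at most $C\eta s_k(z)$.

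Since $x_0\le\|A_k^{-1}\|x_k$, (1) gives $s_k\le Ce^{-\lambda k}x_k$. For small $\eta$ it follows that $x_k(z')\asymp x_k(z)$. By Hölder continuity, $s_k$ and $J_k$ are also comparable at $z$ and $z'$. Hence so are $b_k$ and $G_k$.

**Telescoping.** Let $A_k^n:TM/e_n\to TM/e_{n-k}$ be induced by $D\varphi_k$. Like $A_k$, it is the restriction of $D\varphi_k$ to a plane in the centre-unstable cone, up to uniformly bounded isomorphisms at both ends.

Let $\mathcal I_k$ identify the fibres of $TM/e_{n-k}$ at $z_k$ and $z'_k$, by parallel transport and orthogonal projection. Let $\iota:T_{z'}M/e_n\cong T_{z'}\Sigma\cong\mathbb R^2$. Define

$$H_k^n(z)=\iota\,A_k^n(z')^{-1}\,\mathcal I_k\,A_k^n(z):T_zM\to\mathbb R^2 .$$

The flow is $C^2$ and the connecting curves have bounded curvature. So the one-step quotient maps at $z_k$ and $z'_k$ differ by $O(s_k)$ under these identifications. Since $\|A_k^{-1}\|=\|A_k\|/J_k$, Lemma 3 gives

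$$\|H^n_{k+1}-H^n_k\|\le Cs_k\|A_k(z)\|\,\|A_k(z')^{-1}\|\le CG_k(z)\qquad(k<n).\tag{2}$$

For finite $n$, the holonomy of $e_0$ from $z_n$ to $z_n'$ has derivative $\mathcal I_n+O(s_n)$. Thus the bound (2), with $k=n$, also holds for $D\pi^n-H^n_n$.

For fixed $m$ we have $H^n_m\to H^\infty_m$ uniformly as $n\to\infty$. By (F2), $H_m^\infty$ has Hölder norm at most $Ce^{Cm}$, for an exponent independent of $m$.

**The first component.** The first component of $\iota A^n_k(z')^{-1}$ annihilates $X(z_k')$. By the triangular form, its norm is comparable to $x_k/J_k\le C/J_k$. For first components, (2) therefore improves to

$$Cs_k\|A_k\|/J_k=Cs_k\|A_k^{-1}\|\le Ce^{-\lambda k}.$$

So $D\xi^n$ converges uniformly. Its limit $D\xi$ is within $Ce^{-\lambda m}$ of a function of Hölder norm $Ce^{Cm}$, for every $m$. Hence $D\xi$ is Hölder. It does not vanish on $\Sigma$, so it does not vanish on a small enough box.

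**The second component.** The function $G_k$ varies by a bounded factor on each fibre of $\xi$. Lemma 3 and Fubini's theorem give

$$\int_I\ \sup_{\xi^{-1}(y)}G_k\ dy\le Ce^{-ck}.$$

Let $u_m$ be the second component of $H^\infty_m(\zeta)\zeta'$. Summing (2) over $k\ge m$, we get

$$\limsup_{n\to\infty}\|(\theta^n\circ\zeta)'-u_m\|_{L^1}\le Ce^{-cm}\|\zeta'\|_\infty .$$

Thus $(\theta^n\circ\zeta)'$ is Cauchy in $L^1$. Hence $\theta\circ\zeta$ is absolutely continuous, and its derivative satisfies the same bound. Finally $\|u_m\|_{C^\alpha}\le Ce^{Cm}(1+\|\zeta\|_{C^{1+\alpha}})^2$. Given $\delta$, choose $m$ with $e^{Cm}\asymp\delta^{-\alpha/2}$ and use the decomposition with first term $u_m$. ∎

## 4. A Markov structure

At each singularity fix a small chart adapted to the saddle, with local unstable manifold $W^u_{loc}$. Let $K$ be $\Lambda$ minus small open balls around the singularities. Take the balls so small that $K$ contains the closure of each $W^u_{loc}\setminus\varphi_{-1}W^u_{loc}$. Every forward orbit in $U$ converges to a singularity or accumulates on $K$.

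Cover $K$ by finitely many boxes. From now on $I$ is the disjoint union of their parameter intervals, and $\gamma,\xi,\theta,P$ refer to the relevant box. Choose a finite union of compact intervals $I^0\subset I$ such that the *cores* $\xi^{-1}(\operatorname{int}I^0)$ of the boxes cover $K$. We fix $\alpha$ small enough for the finitely many Hölder exponents below, and then $\kappa$ as in Proposition 4.

A *transition* is a pair $(g,\tau)$ on a compact interval $W\subset I$ such that:

* $g:W\to I$ is a $C^{1+\alpha}$ embedding;
* $\tau:W\to\mathbb R$ is $\alpha$-Hölder and absolutely continuous, with $\|\tau'\|_*<\infty$;
* $\sup_{y\in W,\,s\ge0}e^{\lambda s}d\big(\varphi_{s+\tau(y)}\gamma(y),\varphi_s\gamma(gy)\big)<\infty$.

By Lemma 1, transitions can be inverted and composed, the times adding under composition.

If $z$ and $\varphi_Tz$ lie in boxes, there is a transition defined near $\xi(z)$ with

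$$\xi\circ\varphi_T=g\circ\xi,\qquad\theta\circ\varphi_T=\theta+T-\tau\circ\xi\qquad\text{near }z.\tag{3}$$

To see this, apply Proposition 4 to a transversal curve through $z$ and to its image. In particular, if $\varphi_T\gamma(W)$ lies in a box, we obtain the transition

$$g=\xi\circ\varphi_T\circ\gamma,\qquad\tau=T-\theta\circ\varphi_T\circ\gamma .\tag{4}$$

Since $\ker D\xi=E^s\oplus\mathbb RX$, we can write $|D\xi(u)|=\omega\,|u\wedge X|$. Here the area is taken in $TM/E^s$, and $\omega$ is a positive Hölder function on each box. For the transition (4) this gives

$$|g'(y)|=\frac{\omega(\varphi_T\gamma(y))}{\omega(\gamma(y))}\,J_T(\gamma(y))\ge ce^{\lambda T}.\tag{5}$$

A bar will denote the supremum of a time function. Put $\varepsilon=\lambda/4$.

**Lemma 5.** *The set $I^0$ has a finite cover by open intervals $N\subset I$ with the following property. Each $N$ is partitioned mod 0 into domains of transitions $(g,\tau)$, called moves, with images in $I^0$, such that:*

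*(a) $\tau\ge1$ and $\varphi_{\tau(y)}\overline{P(y)}\subset P(gy)$;*

*(b) $\tau\circ g^{-1}$ and $\log|g'|\circ g^{-1}$ have $\alpha$-Hölder seminorm at most $C$;*

*(c) $|g'|\le e^{C\bar\tau}$ and $\|(\tau\circ g^{-1})'\|_*\le e^{C\bar\tau}$;*

*(d) the sum of the weights $e^{\varepsilon\bar\tau}/\inf|g'|$ over the moves of $N$ is at most $1/4$.*

*Proof.* By compactness it suffices to construct $N$ around each $x\in I^0$. If $\gamma(x)$ does not converge to a singularity, then $\varphi_T\overline{P(x)}$ lies in a core for arbitrarily large $T$. By (5), a single move (4) works on a small neighbourhood of $x$.

Suppose that $\gamma(x)\in W^s(\sigma)$. The curve $\gamma$ is transverse to $W^s(\sigma)$ there, because $TW^s(\sigma)=E^s\oplus\mathbb RX$. By the inclination lemma there is $T_0$ with the following properties. The component $\Gamma_k$ of $\varphi_{T_0+k}\gamma$ in the saddle chart that contains $\varphi_{T_0+k}\gamma(x)$ is a graph over $W^u_{loc}$. These graphs converge in $C^1$ to $W^u_{loc}$. The maps $\varphi_{-1}:\Gamma_{k+1}\to\Gamma_k$ are uniform contractions.

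For $k\ge k_0$, cut each of the two arcs of $\Gamma_k\setminus\varphi_{-1}\Gamma_{k+1}$ into $\lceil e^{\varepsilon k}\rceil$ equal pieces. The preimages of these pieces partition a punctured neighbourhood of $x$. For large $k_0$, each piece lies in a core, together with the images of the corresponding closed plaques. Use (4) with $T=T_0+k$. This gives (a). By (5), the sum in (d) is at most $C\sum_{k\ge k_0}e^{(2\varepsilon-\lambda)k}$, which is small for large $k_0$.

Let $y,y'$ belong to one domain, and let $d_t$ be the distance between their orbits at time $t$. Then $d_t\le Ce^{-c(T-t)}d_T$ for $0\le t\le T$, and

$$d_T\le C\min\big(e^{-\varepsilon k},e^{Lk}|y-y'|\big)\le C|gy-gy'|^{\varepsilon/(L+\varepsilon)}.$$

With (4) and (5), this proves (b). The first bound in (c) follows from (5). The curve $\varphi_T\circ\gamma\circ g^{-1}$ has $C^{1+\alpha}$ norm at most $e^{CT}$, so the second follows from Proposition 4. ∎

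A *tower* consists of a compact interval $Y\subset I$, a countable family $\mathcal H$ of $C^{1+\alpha}$ embeddings $h:Y\to Y$ whose images partition $Y$ mod 0, and absolutely continuous functions $r_h\ge1$ on $Y$. We require that, for some $C,\varepsilon_0>0$:

* **(T1)** $|h'|\le1/4$, and $\log|h'|$ and $r_h$ have $\alpha$-Hölder seminorm at most $C$;
* **(T2)** $\sum_h\|h'\|_\infty e^{\varepsilon_0\bar r_h}<\infty$;
* **(T3)** $|h'|\ge e^{-C\bar r_h}$ and $\|r_h'\|_*\le e^{C\bar r_h}$;
* **(T4)** $d\big(\varphi_{s+r_h(y)}\gamma(hy),\varphi_s\gamma(y)\big)\le Ce^{-\lambda s}$ for $s\ge0$.

**Proposition 6.** *There is a tower whose branches are inverses of compositions of moves. It satisfies $|h'|\le\frac14e^{-\varepsilon\bar r_h}$.*

*Proof.* Partition $I^0$ into finitely many intervals, called cells, each contained in some $N$. Given a subinterval of a cell, apply the moves of that $N$ and cut each image along the cells. Stop the pieces that are full cells. Continue with the others, of which there are at most two for each move.

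By (d), the sum of the products of weights over the pieces still continuing after $n$ steps is at most $2^{-n}$. Hence almost every point stops, and the total time $R_0$ satisfies $\int e^{\varepsilon R_0}<\infty$. We obtain an expanding map $F_0$ with bounded distortion, each branch of which maps onto a cell.

Choose a cell $Y$ in a closed communicating class of the finite transition graph of $F_0$. Take the first return of $F_0$ to $Y$. By bounded distortion, the number of steps before returning has exponential tails, and the time $R_0^{(n)}$ of $n$ steps satisfies $\int e^{\varepsilon R_0^{(n)}}\le C^n$. Hölder's inequality gives (T2) for small $\varepsilon_0$.

Property (T1) follows from (b) by summing a geometric series. Property (T3) follows from (c) and Lemma 1(ii). Property (T4) follows from (a), and the last assertion from (d). ∎

## 5. Exponential mixing from a nondegenerate tower

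Call a tower *degenerate* if there is an absolutely continuous $v:Y\to\mathbb R$ such that $r_h-v+v\circ h$ is constant for each $h$.

**Theorem 7.** *If some tower is nondegenerate, then $\mu$ mixes exponentially.*

Fix a nondegenerate tower and rescale $Y$ to $[0,1]$. Define $F$ and $R$ by $F\circ h=\mathrm{id}$ and $R\circ h=r_h$. The Gibbs–Markov map $F$ has a mixing invariant probability $\nu=\varrho\,dx$, where $\varrho$ is positive and $\alpha$-Hölder. For a word $w=(h_1,\dots,h_n)$, with prefixes $w|k$, put

$$H_w=h_n\circ\dots\circ h_1,\qquad R_w=\sum_{k=1}^nr_{h_k}\circ H_{w|k-1},\qquad p_w=\frac{(\varrho\circ H_w)|H_w'|}{\varrho}.$$

Then $\sum_{|w|=n}p_w=1$. The functions $R_w$ and $\log p_w$ have uniformly bounded Hölder seminorms.

### 5.1 Non-concentration of slopes

Choose $x$ with law $\nu$, and then an infinite word $w=(h_1,h_2,\dots)$ with cylinder probabilities $p_{w|n}(x)$. Call the joint law $\mathbb P$, and call the law of $w$ alone $Q$. Bounded distortion gives $\mathbb P\asymp\mathrm{Leb}\otimes Q$.

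Code $x$ by its itinerary $(h_0,h_{-1},\dots)$ under $F$. Then $(h_i)_{i\in\mathbb Z}$ is stationary, with shift $\mathsf T(x,w)=(h_1x,(h_2,h_3,\dots))$. It is *quasi-independent*: the conditional law of $(h_i)_{i>j}$ given $(h_i)_{i\le j}$ is within a constant factor of the unconditional law.

By (T2), (T3) and Lemma 1(ii), the limit $S_w=\lim_nR'_{w|n}$ exists for $Q$-almost every $w$. Moreover, for some small $p\in(0,1)$,

$$\int\|S_w-R'_{w|n}\|_*^p\,dQ\le C\sum_{k>n}4^{-p\kappa k}\int e^{Cp\bar r_{h_k}}dQ\le Ce^{-cn}\qquad(n\ge0).\tag{6}$$

The *slope* $S(x,w)=S_w(x)$ satisfies, almost surely,

$$S=R'_{w|j}(x)+H'_{w|j}(x)\,S\circ\mathsf T^j .\tag{7}$$

**The slope is not almost surely a function of $x$.** Such a function would be integrable, since it would equal $S_w$ for typical $w$. By (7) with $j=1$, its primitive would make the tower degenerate.

**Proposition 8.** *There are $C,c>0$ such that $\mathbb P(|S-a(x)|\le\eta)\le C\eta^c$ for every measurable function $a$ and every $\eta>0$.*

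*Proof.* Functions of $x$ form a closed set under convergence in probability. So there is $\eta_0>0$ with

$$\mathbb P(|S-a(x)|>3\eta_0)\ge2\eta_0\quad\text{for all }a.\tag{8}$$

**Local approximations.** Let $S_m(x,w)$ be the average of $R'_{w|m}$ over the cylinder of depth $m$ containing $x$. It depends only on $h_{-m+1},\dots,h_m$. By (6), Lemma 1(i) and Jensen's inequality, $\mathbb E|S-S_m|^p\le Ce^{-cm}$. Hence, for some $c_1>0$, the events

$$E_k=\{|S_{k+1}-S_k|>e^{-c_1k}\}$$

have probability at most $Ce^{-c_1k}$. The event $E_k$ depends on a window of $2k+2$ coordinates.

We will fix $m$ large. Call $j\in\{0,\dots,N-1\}$ *bad* if $\mathsf T^j(x,w)\in E_k$ for some $k\ge m$. If $j$ is not bad and $m$ is large, then $|S-S_m|\circ\mathsf T^j\le\eta_0$.

**Few times are bad.** Let $\delta>0$. If at least $\delta N$ times are bad, the Vitali covering lemma gives disjoint windows, of total length at least $\delta N/3$, on which the corresponding events occur. By quasi-independence, a specified family of disjoint windows with lengths $\ell_i$ has probability at most $\prod_ie^{-2c_2\ell_i}$. Here $c_2=c_1/8$ and $m$ is large. Summing over all families gives

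$$\mathbb P(\text{at least }\delta N\text{ bad times})\le e^{-c_2\delta N/3}\Big(1+\sum_{k\ge m}e^{-c_2(2k+2)}\Big)^N\le e^{-c_2\delta N/6},\tag{9}$$

provided $m$ is large in terms of $\delta$.

**Many times miss the target.** Put $a_j=(a(x)-R'_{w|j}(x))/H'_{w|j}(x)$, which is a function of $(h_i)_{i\le j}$. Call $j$ a *miss* if $|S_m\circ\mathsf T^j-a_j|>2\eta_0$. This event is determined by $(h_i)_{i\le j+m}$.

For large $m$, (8) gives $\mathbb P(|S_m-a'(x)|>2\eta_0)\ge\eta_0$ for every $a'$. Once $(h_i)_{i\le j-m}$ is fixed, $a_j$ is a function of $h_{j-m+1},\dots,h_j$. By quasi-independence and stationarity, the conditional probability that $j$ is a miss is therefore at least some $\delta_0>0$. This constant does not depend on $m$.

Now take $\delta=\delta_0/4$ and fix $m$ so that (9) holds. In each residue class modulo $2m$, the misses dominate independent trials with success probability $\delta_0$. Thus there are at least $\delta_0N/2$ misses, outside an event of probability $Ce^{-cN}$.

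**Conclusion.** Outside an event of probability $Ce^{-cN}$, some $j<N$ is a miss and is not bad. Then (7) gives

$$|S-a(x)|>\eta_0|H'_{w|j}(x)|\ge\eta_0|H'_{w|N}(x)|.$$

By (T2) and (T3), $\mathbb E|H'_{w|N}(x)|^{-p}\le C^N$ for small $p$. Hence

$$\mathbb P(|S-a|\le\eta)\le Ce^{-cN}+C^N(\eta/\eta_0)^p .$$

Take $N$ to be a small multiple of $\log(1/\eta)$. ∎

### 5.2 Twisted transfer operators

Fix a Hölder exponent $\vartheta\le\alpha$ with $\vartheta L\le\varepsilon_0/4$. The operators

$$\mathcal L_su=\sum_hp_h\,e^{-sr_h}\,u\circ h$$

on $C^\vartheta(Y)$ are holomorphic in $s$ for $|\operatorname{Re}s|<\varepsilon_0/2$. The operator $\mathcal L_0$ has a spectral gap. From (T1) we get the Lasota–Yorke inequalities

$$\|\mathcal L^n_{ib}u\|_\infty\le\|u\|_\infty,\qquad|\mathcal L_{ib}^nu|_\vartheta\le C(1+|b|)\|u\|_\infty+4^{-\vartheta n}|u|_\vartheta .\tag{10}$$

**Lemma 9.** *Let $\Delta$ be real and absolutely continuous on $Y$. For $b\ge1$ and $0<\eta\le1$,*

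$$\Big|\int_Yue^{ib\Delta}dx\Big|\le C\|u\|_{C^\vartheta}\Big(b^{-\vartheta/2}+\frac{(1+\|\Delta'\|_*)\,b^{-\kappa/2}}{\eta}+\mathrm{Leb}\{|\Delta'|<2\eta\}\Big).$$

*Proof.* Partition $Y$ into equal intervals $Z$ of length comparable to $b^{-1/2}$. Replacing $u$ by a constant on each $Z$ costs the first term. Let $a_Z$ be the average of $\Delta'$ on $Z$. By Lemma 1,

$$\mathcal E:=\sum_Z\int_Z|\Delta'-a_Z|\le Cb^{-\kappa/2}\|\Delta'\|_* .$$

If $|a_Z|\ge\eta$, write $1=\Delta'/a_Z+(a_Z-\Delta')/a_Z$ and integrate the first part exactly. This gives

$$\Big|\int_Ze^{ib\Delta}\Big|\le\frac1\eta\Big(\frac2b+\int_Z|\Delta'-a_Z|\Big).$$

The remaining intervals have total length at most $\mathrm{Leb}\{|\Delta'|<2\eta\}+\mathcal E/\eta$. Sum over $Z$. ∎

**Proposition 10.** *There is $\varepsilon_1>0$ such that $(1-\mathcal L_s)^{-1}$ is holomorphic on $|\operatorname{Re}s|\le\varepsilon_1$, except for a simple pole at $0$ whose residue has the constants as its range. Its norm is at most $C|s|^C$ when $|\operatorname{Im}s|\ge1$.*

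*Proof.* **High frequencies.** By symmetry, consider large $b>0$. Put $\|u\|_b=\|u\|_\infty+|u|_\vartheta/b$. Let $\|u\|_b\le1$ and $n\ge A\log b$, where $A$ is a large constant. For $|w|=n$, the function $u_w=p_w\,(u\circ H_w)$ has $C^\vartheta$ norm at most $CQ[w]$, where $[w]$ is the cylinder of $w$. We have

$$\int|\mathcal L^n_{ib}u|^2dx=\sum_{|w|=|w'|=n}\int u_w\overline{u_{w'}}\,e^{ib(R_{w'}-R_w)}dx .$$

Apply Lemma 9 with $\eta=b^{-\kappa/8}$. By (6), the pairs with $\|R'_{w'}-R'_w\|_*>b^{\kappa/8}$ have $Q\otimes Q$-measure at most $Cb^{-c}$. For these we use the trivial bound. By (6) and Proposition 8 with $a=S_{w'}$,

$$\iint\mathrm{Leb}\{|R'_{w|n}-R'_{w'|n}|<2\eta\}\,dQ\,dQ\le C\eta^c+C\eta^{-p}e^{-cn}\le Cb^{-c}.$$

Therefore $\int|\mathcal L_{ib}^nu|^2d\nu\le Cb^{-c}$. Cauchy–Schwarz, the spectral gap and (10) now give

$$|\mathcal L^{2n}_{ib}u|^2\le\mathcal L_0^n\big(|\mathcal L_{ib}^nu|^2\big)\le Cb^{-c}+Ce^{-cn}b .$$

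Applying (10) once more, we obtain

$$\|\mathcal L_{ib}^{3n}\|_b\le Cb^{-c}\qquad(n\ge A\log b).\tag{11}$$

Take $n=\lceil2A\log b\rceil$. On a disc of small fixed radius around $ib$ we have $\|\mathcal L_s\|_b\le C$, so $\|\mathcal L_s^k\|_b\le b^C$ for $k\le3n$. On the vertical diameter of this disc, (11) gives $\|\mathcal L_s^{3n}\|_b\le Cb^{-c}$.

Apply the two-constants theorem to the subharmonic function $\log\|\mathcal L_s^{3n}\|_b$ on each half-disc. For large $b$ it gives $\|\mathcal L_s^{3n}\|_b\le1/2$ on a smaller disc, whose radius is independent of $b$. The polynomial resolvent bound follows.

**Bounded frequencies.** By (10), $\mathcal L_{ib}$ has essential spectral radius less than $1$. Suppose that $\mathcal L_{ib}u=u$ with $u\neq0$ and $b\ne0$. Then $|u|\le\mathcal L_0|u|$, so $|u|$ is constant. Equality in the triangle inequality gives $e^{-ibR_w}u\circ H_w=u$ for every finite word $w$. Letting the length tend to infinity, we get

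$$\exp\Big(-ib\int_0^xS_w\Big)=\frac{u(x)}{u(0)}\qquad\text{for $Q$-almost every }w.$$

Then $S$ is a function of $x$, a contradiction.

At $s=0$ the leading eigenvalue is simple and has derivative $-\int R\,d\nu\ne0$. Compactness completes the proof. ∎

### 5.3 Proof of Theorem 7

By mollification it suffices to treat $\Phi,\Psi$ of Lipschitz norm at most $1$. Let $\mathcal C(t)$ be their correlation function. It is Lipschitz in $t$.

Let $\psi_t$ be the suspension semiflow of $F$ with roof $R$, and let $\nu^R$ be its invariant probability. For $T\ge0$ define

$$\Phi^T(y,\ell)=\Phi(\varphi_{T+\ell}\gamma(y)),\qquad0\le\ell<R(y),$$

and define $\Psi^T$ likewise. Let $\mathcal C_T(t)$ be their correlation function under $\psi_t$.

Successive returns are at least one time unit apart. Summing (T4) over them gives

$$\big|\Phi^T(\psi_t(y,0))-\Phi(\varphi_{T+t}\gamma(y))\big|\le Ce^{-\lambda T}\qquad(t\ge0),$$

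and similarly for $\Psi$. The set of $\mu$-generic points in a box is a union of fibres of the submersion $\xi$. So by (F3), $\gamma(y)$ is generic for almost every $y$. Comparing time averages gives

$$|\mathcal C(t)-\mathcal C_T(t)|\le Ce^{-\lambda T}\qquad(t\ge0).\tag{12}$$

Subtract from $\Psi^T$ its mean, and put

$$\Phi_s(y)=\int_0^{R(y)}e^{s\ell}\Phi^T(y,\ell)\,d\ell,\qquad\Psi_s(y)=\int_0^{R(y)}e^{-s\ell}\Psi^T(y,\ell)\,d\ell .$$

Split the Laplace transform of $\mathcal C_T$ according to the number of returns. For small $\operatorname{Re}s>0$ this gives Pollicott's formula [Po]:

$$\widehat{\mathcal C}_T(s)=\mathcal J(s)+\frac1{\int R\,d\nu}\int\Psi_s\,(1-\mathcal L_s)^{-1}\mathcal L_s\Phi_s\,d\nu .$$

The term $\mathcal J$ comes from orbit segments with no return. We may assume $\varepsilon_1\le\varepsilon_0/4$. By (T2), $\mathcal J$ is holomorphic and bounded on $|\operatorname{Re}s|\le\varepsilon_1$, and $\|\Psi_s\|_{L^1}\le C$ there.

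The function $y\mapsto\Phi(\varphi_{T+\ell}\gamma(hy))$ has $C^\vartheta$ norm at most $Ce^{\vartheta L(T+\ell)}$. By (T1), (T2) and the choice of $\vartheta$,

$$\|\mathcal L_s\Phi_s\|_{C^\vartheta}\le C(1+|s|)e^{CT}.$$

The pole at $0$ cancels, because $\int\Psi_0\,d\nu=0$. So $\widehat{\mathcal C}_T$ extends holomorphically to the strip, where it is bounded by $Ce^{CT}(1+|s|)^C$.

Convolve $\mathcal C_T$ with a smooth probability density rescaled to $[0,\delta]$. Move the contour of Laplace inversion to $\operatorname{Re}s=-\varepsilon_1$. Together with (12), this gives

$$|\mathcal C(t)|\le C\big(\delta+e^{-\lambda T}+\delta^{-C}e^{CT}e^{-\varepsilon_1t}\big)\qquad(t\ge1).$$

Take $T=\varepsilon_2t$ and $\delta=e^{-\varepsilon_2t}$, with $\varepsilon_2$ small. ∎

## 6. The degenerate case

In this section assume that $\mu$ does not mix exponentially. By Theorem 7, **every** tower is degenerate. Fix the tower of Proposition 6 and its function $v$.

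### 6.1 A local time coordinate

**Lemma 11.** *If $(g,\tau)$ is a transition with domain $W\subset Y$ and image in $Y$, then $v\circ g-v-\tau$ is constant.*

*Proof.* Take a cylinder $H_w(Y)\subset g(W)$ of large depth. Put $h_*=g^{-1}\circ H_w$ and $r_*=\tau\circ h_*+R_w$. Form a new tower from the branch $(h_*,r_*)$ and the branches $(H_{w'},R_{w'})$, where $H_{w'}(Y)$ runs over the maximal cylinders with interior disjoint from $h_*(Y)$.

Properties (T1), (T3) and (T4) are preserved by these compositions. To check (T2), note that the parent of each maximal cylinder contains an endpoint of $h_*(Y)$ in its interior. So there are at most two parents of each depth $n$. Each parent $w''$ satisfies $\|H_{w''}'\|_\infty e^{\varepsilon\bar R_{w''}}\le4^{-n}$, by Proposition 6. Summing over their children proves (T2).

The new tower is degenerate, with some function $\tilde v$. For any branch $H_{w'}$, the function $(\tilde v-v)-(\tilde v-v)\circ H_{w'}$ is constant. Since $H_{w'}$ is a contraction and $\tilde v-v$ is continuous, $\tilde v-v$ is constant. The equation for $h_*$ now says that $v\circ g-v-\tau$ is constant on $h_*(Y)$.

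Intervals of this form cover almost all of $W$, and $v\circ g-v-\tau$ is absolutely continuous. So it is constant on $W$. ∎

Let $\Omega\subset I$ be the open set of points that have a neighbourhood mapped into $\operatorname{int}Y$ by some transition $(g,\tau)$. By Lemma 11, the local function $v\circ g-\tau$ does not depend on this transition, up to an additive constant. So it defines a continuous extension of $v$ to each component of $\Omega$. For every transition, on the interior of its domain,

$$y\in\Omega\iff gy\in\Omega,\qquad\text{and}\qquad v\circ g-v-\tau\ \text{ is locally constant on }\Omega .\tag{13}$$

### 6.2 Proof of Theorem A

**Step 1: a map with finitely many branches.** A *side* is a point $x\in I^0$ together with a direction, left or right, pointing into $I^0$.

Suppose that $\gamma(x)\in W^s(\sigma)$. As $y\to x$ from a given side, the orbit of $\gamma(y)$ passes near $\sigma$ and follows one separatrix. We say that this separatrix is *attached* to the side. Fix a point $z$ of the separatrix inside a core, and a continuous passage time $T(y)\to\infty$ with $\varphi_{T(y)}\gamma(y)\to z$.

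The formulas (4) do not change when $T$ is varied slightly. So, with $T=T(y)$, they define a single branch on a one-sided neighbourhood of $x$, which is locally a transition. Near points $x$ that do not converge to a singularity, use single moves as in Lemma 5.

By compactness we obtain a finite set $D\supset\partial I^0$, a map $f:I^0\setminus D\to I^0$ and a time function $\tau$. The pair $(f,\tau)$ is locally a transition, satisfies Lemma 5(a), and has $|f'|\ge2$. The map $f$ acts on sides by one-sided limits. Each side is of one of two kinds:

* *regular*: the branch extends across the point as a transition satisfying Lemma 5(a);
* *singular*: $\gamma(x)$ converges to a singularity and $\tau\to\infty$ at the side.

Choose $y_0\in\operatorname{int}Y$ such that $\gamma(y_0)$ is generic for $\mu$ and the orbit $y_n=f^n(y_0)$ avoids $D$. The forward orbit of $\gamma(y_0)$ accumulates on all of $\Lambda$. In particular, the $y_n$ are distinct.

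Let $\mathcal S$ be the set of sides from which the sequence $(y_n)$ accumulates. Passing to subsequences shows that $f(\mathcal S)\subset\mathcal S$.

**Step 2: finiteness.** By (13), $y_n\in\Omega$ for all $n$. Let $\Omega_n$ be the component containing $y_n$. If $\Omega_n$ misses $D$, then $|\Omega_{n+1}|\ge2|\Omega_n|$. Only finitely many components meet $D$, and $D$ cuts them into finitely many intervals. So there is $\delta>0$ with

$$|\Omega_{n+1}|\ge\min(2|\Omega_n|,\delta)\quad\text{for all }n.$$

The orbit therefore visits only finitely many components. It follows that every side in $\mathcal S$ has a one-sided neighbourhood in $\Omega$. It also follows that the set $\mathcal S_\partial$ of sides in $\mathcal S$ based outside $\Omega$ is finite.

**Step 3: $v$ is bounded below at every side in $\mathcal S$.** Let $\mathcal B$ be the set of sides in $\mathcal S$ at which $v$ is unbounded below. Then $\mathcal B\subset\mathcal S_\partial$, so $\mathcal B$ is finite. Since $v=v\circ f-\tau+\text{const}$ and $\tau>0$, every preimage in $\mathcal S$ of a side of $\mathcal B$ lies in $\mathcal B$.

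Suppose that $\mathcal B\ne\emptyset$. Let $d_n\in(0,\infty]$ be the distance from $y_n$ to the nearest side of $\mathcal B$ that points towards it. Then $\liminf d_n=0$.

We claim that there are $\eta>0$ and $n_0$ such that $d_n\le d_{n+1}/2$ whenever $n\ge n_0$ and $d_{n+1}<\eta$. If not, there is a sequence of counterexamples along which $y_{n+1}$ tends to a side of $\mathcal B$ and $y_n$ tends to a preimage of that side. This preimage lies in $\mathcal B$, and $|f'|\ge2$ gives a contradiction.

Iterating the claim backwards from arbitrarily large $n$ with $d_n<\eta$ gives $d_{n_0}=0$, which is impossible. Hence $\mathcal B=\emptyset$.

**Step 4: orbits of singular sides.** Let $\mathfrak s\in\mathcal S$ be singular. At $\mathfrak s$, the function $v$ is bounded below and $\tau\to\infty$. By (13), $v\to+\infty$ at $f(\mathfrak s)$, and hence at $f^k(\mathfrak s)$ for every $k\ge1$. These sides therefore lie in the finite set $\mathcal S_\partial$. So they eventually form a cycle, say of length $m$.

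This cycle contains no singular side. Near such a side, (13) would give $v\le v\circ f^m-1$. Iterating the contracting inverse branch would make $v$ unbounded below there, contrary to Step 3.

Let $x\notin\Omega$ be a base point of the cycle. All sides of the cycle are regular, so $\varphi_T\overline{P(x)}\subset P(x)$ for some $T>0$. Hence $P(x)$ meets a periodic orbit $q\subset\Lambda$, and $P(x)\subset W^s(q)$.

The separatrix attached to $\mathfrak s$ passes through the plaques of $f(\mathfrak s),f^2(\mathfrak s),\dots$, up to and including the next singular side. If there is a next singular side, the separatrix converges to a singularity. Otherwise it converges to $q$. In particular, the separatrix attached to the last singular side in the orbit of $\mathfrak s$ converges to $q$.

**Step 5: every separatrix is attached to a side in $\mathcal S$.** Take a point $z$ on the separatrix whose backward orbit avoids the closures of all boxes. Choose $u_j\to\infty$ with $\varphi_{u_j}\gamma(y_0)\to z$.

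The orbit of $\gamma(y_0)$ lies in $P(y_n)$ at time $t_n=\sum_{k<n}\tau(y_k)$. Define $n_j$ by $t_{n_j}\le u_j<t_{n_j+1}$. By the choice of $z$, we have $u_j-t_{n_j}\to\infty$. So, along a subsequence, $y_{n_j}$ tends to a singular side. Moreover $\varphi_{u_j-t_{n_j}}\gamma(y_{n_j})\to z$. Hence $z$ lies on the separatrix attached to that side.

Steps 4 and 5 prove assertion (1). Since $\Lambda$ contains a singularity, they also provide a point $x$ and an orbit $q$ as in Step 4, with a separatrix converging to $q$.

**Step 6: the orbit $p$.** Since $|h'|\le1/4$, some branch of the tower has image in $\operatorname{int}Y$. By Lemma 5(a), the plaque over its fixed point meets a periodic orbit $p\subset\Lambda$.

An orbit in $W^u(p)\cap W^s(q)$ would pass through $\xi^{-1}(\operatorname{int}Y)$ and later through $P(x)$. By (3) and (13), this would give $x\in\Omega$. Hence $W^u(p)\cap W^s(q)=\emptyset$, which proves assertion (2). ∎

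### 6.3 Proof of Theorem C

Let $\Lambda$ be hyperbolic, and keep the assumption of this section. Every weak stable manifold of a point of $\Lambda$ meets $\Lambda$ densely. The open set $\xi^{-1}(\operatorname{int}Y)$ meets $\Lambda$, as in Step 6. So (3) and (13) give $\xi(z)\in\Omega$ for every point $z\in\Lambda$ in a box.

The continuous local functions $\Theta=\theta+v\circ\xi$ are therefore defined near all of $\Lambda$. They are constant on local strong stable leaves. By (3) and (13), they agree on overlaps up to locally constant functions, and $\Theta\circ\varphi_T-\Theta$ is locally constant.

Thus the increment of $\Theta$ along a strong unstable arc is well defined and invariant under the flow. It tends to zero under backward iteration, by compactness. So it is zero. Hence $\pi$ maps each local strong unstable arc into a curve $\theta+v(\xi)=\text{const}$. Two such arcs through points of one local strong stable leaf therefore have the same projection near those points. This is joint integrability. ∎

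## 7. Proof of Theorem B

We use the standard geometric Lorenz construction [GW]. Near the origin the field is

$$\dot x=x,\qquad\dot y=-K_0y,\qquad\dot z=-\beta z,$$

with $K_0$ large and $0<\beta<1$. The flow preserves and strongly contracts a foliation by $y$-lines. The quotient of the return map, on an interval slightly larger than $[-1,1]$, is

$$f(x)=\operatorname{sgn}(x)\,(A|x|^\beta-1).$$

For $\beta$ close to $1$, the implicit function theorem gives $A$ close to $\sqrt2$ with $A(A-1)^\beta=2-A$. Put $a=A-1$. Then $\inf f'>1$ and

$$f(0^\pm)=\mp1,\qquad f(\pm1)=\pm a,\qquad f(\pm a)=\mp a .$$

The points $-a,0,a$ define a Markov partition of $[-1,1]$ with irreducible transition matrix. So the attracting set $\Lambda$ is transitive. The set $Z=\{\pm1,\pm a\}$ satisfies $f^{-1}(Z)=Z$. Define

$$v(x)=-\beta^{-1}\log|(x^2-1)(x^2-a^2)| .$$

The logarithmic singularities of $v\circ f$ and $v$ cancel at every point of $Z$. Near $0$ we have $f^2-1=A|x|^\beta(A|x|^\beta-2)$, where $f^2$ is the square. Hence

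$$v\circ f-v=-\log|x|+u_1(x)+u_2(|x|^\beta)$$

for smooth functions $u_1,u_2$.

The passage through the linear region takes time $-\log|x|$, up to a constant. The exit coordinate is proportional to $|x|^\beta$. We slow the flow before and after this passage, by smooth factors that are constant on $y$-lines and equal to $1$ near the origin. In this way we can add to the return time any sufficiently large smooth functions of $x$ and of $|x|^\beta$. For a large constant $T_0$, we thus make the return time equal to

$$T_0+v\circ f-v .$$

The resulting attractor is singular-hyperbolic. Indeed, the $y$-direction is still invariant. For every ergodic measure, its exponent is negative and smaller than both quotient exponents. The quotient exponents are $-\beta$ and $1$ at the origin. For any other ergodic measure they are $0$ and a positive number, so their sum is always positive. By the semi-uniform subadditive ergodic theorem, these strict inequalities give uniform contraction, domination and area expansion.

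Consider a point reached $\ell$ time units after its last crossing of the section, at coordinate $x\notin Z$. Set

$$E=\exp\big(2\pi i\,(\ell+v(x))/T_0\big).$$

The formula for the return time gives $E\circ\varphi_t=e^{2\pi it/T_0}E$. The function $E$ is defined on all of $\Lambda$, except at the origin and on the stable manifold of the periodic orbit over $\{\pm a\}$. This exceptional set is invariant and $\mu$-null. Hence $\mu$ is not weakly mixing.

Finally, $E$ is continuous and almost constant on some nonempty open set $V\subset\Lambda$. Then $\varphi_t(V)\cap V=\emptyset$ for all $t\in T_0(\mathbb N+\frac12)$. So $\Lambda$ is not topologically mixing. ∎
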